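\documentclass{compositio}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\kk}{\mathbf k}\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\cA}{\mathcal A}\newcommand{\cS}{\mathcal S}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cW}{\mathcal W}\newcommand{\cK}{\mathcal K}
\newcommand{\E}{\mathsf E}\newcommand{\tG}{\widetilde G}\newcommand{\tU}{\widetilde U}
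\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{A $q$-analogue of the Kaneko--Zagier isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the algebra of cyclotomic analogues of finite multiple zeta values is isomorphic to the graded algebra of $q$-multiple zeta values modulo the Eisenstein series $E_2,E_4,E_6$. This is the $q$-counterpart of the Kaneko--Zagier conjecture, and it holds unconditionally. It follows that the cyclotomic analogues form a polynomial algebra, and that their dimension problem is equivalent to Okounkov's dimension problem for $q$-multiple zeta values. The proof rests on a difference equation with two periods, which links the unit disc to the roots of unity.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to prove a $q$-analogue of the conjecture of Kaneko and Zagier. On one side are the finite multiple harmonic $q$-series at a $p$-th root of unity, taken modulo $p$. On the other side are the infinite series in the unit disc, taken modulo quasimodular forms. We show that the two generate the same algebra.

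An index is a tuple $\kk=(k_1,\dots,k_r)$ of positive integers. Its weight is $\wt(\kk)=k_1+\dots+k_r$, its depth is $r$, and it is admissible if $k_1\ge2$ or $r=0$. Let $\cZ$ be the $\Q$-algebra of multiple zeta values, and let $\cZ_\cA$ be the subalgebra of $\cA=\prod_p\F_p/\bigoplus_p\F_p$ spanned by the finite multiple zeta values
\[
\zeta_\cA(\kk)=\Big(\sum_{p>m_1>\dots>m_r>0}m_1^{-k_1}\cdots m_r^{-k_r}\bmod p\Big)_p .
\]
Kaneko and Zagier \cite{KZ} conjecture an isomorphism
\begin{equation}\label{eq:KZ}
\cZ_\cA\overset{?}{\simeq}\cZ/\zeta(2)\cZ
\end{equation}
that takes $\zeta_\cA(\kk)$ to the symmetric multiple zeta value $\zeta_\cS(\kk)$. Bachmann, Takeyama and Tasaka \cite{BTT} recovered both values from
\[
z_n(\kk;q)=\sum_{n>m_1>\dots>m_r>0}\ \prod_{j=1}^r\frac{q^{(k_j-1)m_j}}{[m_j]_q^{k_j}},\qquad [m]_q=\frac{1-q^m}{1-q},
\]
evaluated at a primitive $n$-th root of unity $\zeta_n$. They introduced the \emph{cyclotomic analogues}
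\[
Z(\kk)=\big(z_p(\kk;\zeta_p)\bmod p\big)_p\ \in\ \cA^\cyc=\prod_p\Z[\zeta_p]/(p)\Big/\bigoplus_p\Z[\zeta_p]/(p).
\]
Let $\cZ_k^\cyc$ be the $\Q$-span of those of weight $k$, and put $\cZ^\cyc=\sum_k\cZ_k^\cyc$. By \cite[\S3]{BTT} we have $\cZ^\cyc_k\cZ^\cyc_l\subset\cZ^\cyc_{k+l}$ and $\varpi:=(1-\zeta_p)_p\in\cZ_1^\cyc$. The same paper gives the upper bounds
\begin{equation}\label{eq:table}
1,\ 1,\ 1,\ 2,\ 2,\ 4,\ 5,\ 8,\ 12,\ 17,\ 27,\ 38,\ 57
\end{equation}
for $\dim\cZ_k^\cyc$ with $0\le k\le12$, and expects them to be sharp. It proposes no formula for these numbers and no counterpart of the right-hand side of \eqref{eq:KZ}.

To describe this counterpart, let $\cZ_{q,\le k}\subset\Q[[q]]$ be the span of the $q$-multiple zeta values
\[
\zeta_q(\kk)=\sum_{m_1>\dots>m_r>0}\ \prod_{j=1}^r\frac{q^{(k_j-1)m_j}}{(1-q^{m_j})^{k_j}}\qquad(\kk\text{ admissible},\ \wt(\kk)\le k).
\]
We record the weight by an indeterminate $\hbar$ and form the graded algebra
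\[
\cQ=\bigoplus_{k\ge0}\hbar^k\cZ_{q,\le k}.
\]
It contains $\E_j=\hbar^jE_j$ for $j=2,4,6$, where $E_j$ is the Eisenstein series with constant term $1$. In Definition \ref{def:sym} we construct the \emph{symmetric $q$-multiple zeta value} $Z_\cS(\kk)\in\cQ$ by an explicit recursion. Our main result is the following.

\begin{theorem}\label{main1}
The algebra $\cZ^\cyc$ is graded by the weight, and there is an isomorphism of graded $\Q$-algebras
\[
\cZ^\cyc\ \xrightarrow{\ \sim\ }\ \cQ/(\E_2,\E_4,\E_6),\qquad Z(\kk)\longmapsto Z_\cS(\kk),\quad\varpi\longmapsto\hbar .
\]
\end{theorem}

For instance, $Z(2,1)$ corresponds to $\hbar^3\big(-\frac1{24}+\frac32\sum_{m,n>0}n^2q^{mn}\big)$.

Behind Theorem \ref{main1} lies a statement in characteristic zero. It assigns to every $q$-multiple zeta value a value at $\zeta_n$, in such a way that all relations are preserved and $E_j$ takes the value $n^j$. Let $\hbar'$ be another indeterminate of weight one, and set
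\[
\cN=\cQ[\hbar']\big/\big(\E_2-\hbar'^2,\ \E_4-\hbar'^4,\ \E_6-\hbar'^6\big).
\]
The element $Z_\cS(\kk)$ is the constant term of a polynomial $Z_\cS(\kk;\hbar')\in\cQ[\hbar']$.

\begin{theorem}\label{main2}
The algebra $\cN$ is generated by $\hbar$, $\hbar'$ and the $Z_\cS(\kk;\hbar')$. For each primitive $n$-th root of unity $\zeta_n$ there is an algebra homomorphism $\cN\to\Q(\zeta_n)$ with
\[
\hbar\longmapsto1-\zeta_n,\qquad\hbar'\longmapsto n(1-\zeta_n),\qquad Z_\cS(\kk;\hbar')\longmapsto z_n(\kk;\zeta_n).
\]
\end{theorem}

We also determine the algebraic structure. Put $o_k=\dim\cZ_{q,\le k}/\cZ_{q,\le k-1}$.

\begin{theorem}\label{main3}
The algebra $\cZ^\cyc$ is a polynomial algebra, and $\cZ^\cyc/\varpi\cZ^\cyc$ is the Hopf algebra of functions on a graded prounipotent group. Moreover,
\[
\sum_{k\ge0}\dim_\Q\cZ_k^\cyc\,X^k=(1+X)(1-X^4)(1-X^6)\sum_{k\ge0}o_kX^k .
\]
\end{theorem}

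Hirose, Maesaka and Watanabe \cite{HMW} express each $\zeta_q(\kk)$ by values whose indices have all entries at least $2$, and their formula does not raise the weight. Hence the $o_k$ are the graded dimensions of Okounkov's algebra \cite{O}. He conjectured that their generating series is $1/D(X)$, where
\[
D(X)=1-X^2-X^3-X^4-X^5+X^8+X^9+X^{10}+X^{11}+X^{12}.
\]

\begin{corollary}
Okounkov's dimension conjecture is equivalent to the formula
\[
\sum_{k\ge0}\dim_\Q\cZ_k^\cyc\,X^k=\frac{(1+X)(1-X^4)(1-X^6)}{D(X)}.
\]
The equivalence also holds up to any given weight.
\end{corollary}

The coefficients of this series are the numbers \eqref{eq:table}, followed by $84,125,185,273,\dots$. For the role of cusp forms in $D(X)$ see \cite{BKu}. For the identification of the associated graded algebra of $q$-multiple zeta values with the algebra of multiple Eisenstein series see \cite{BKa}.

We prove neither Okounkov's conjecture nor \eqref{eq:KZ}. Concerning the latter, Yasuda \cite{Y} showed that the symmetric values span the right-hand side, and the first assertion of Theorem \ref{main2} is a $q$-analogue of his theorem. See \cite{Se} for the present state of \eqref{eq:KZ}. Earlier work on $z_n(\kk;\zeta_n)$, such as \cite{BTT,TT,Ma}, constructs families of relations. Theorem \ref{main1} characterizes all relations, and in Section \ref{sec:KZ} we deduce from it the existence of the map $\cZ^\cyc\to\cZ/\zeta(2)\cZ$ predicted in \cite{BTT}.

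Several of our tools have predecessors. The composition law in Section \ref{sec:arrows} is a variant of the Ihara product \cite{Ra}. The definition of $Z_\cS$ is modelled on the description of $\zeta_\cS$ by conjugation with the Drinfeld associator \cite{J,Hi}; a symmetrization of multiple Eisenstein series is studied in \cite{HST}. The integrals in Section \ref{sec:diff} are of the kind used by Takeyama \cite{T} to deform multiple zeta values. In depth one they give period functions in the sense of Lewis and Zagier \cite{LZ}, which Bettin and Conrey \cite{BC} related to cotangent sums. Proposition \ref{prop:generic} is an argument from difference Galois theory \cite{PS}.

The paper is organized as follows. In Section \ref{sec:sym} we introduce a groupoid of gauge transformations and define $Z_\cS(\kk)$. In Section \ref{sec:diff} we solve a difference equation with two periods and relate its solution to the $q$-series and to the roots of unity. In Section \ref{sec:alg} we study the group generated by these solutions and prove Theorem \ref{main2}. The last section treats the reduction modulo $p$ and contains the proofs of Theorems \ref{main1} and \ref{main3}.

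\section{Symmetric $q$-multiple zeta values}\label{sec:sym}

\subsection{Definitions}

In this subsection we fix the notation for generating series.

Let $a_1,a_2,\dots$ be noncommuting indeterminates, and write $a_\kk=a_{k_1}\cdots a_{k_r}$. For a commutative $\Q$-algebra $R$, let $\cW_R$ be the ring of all formal sums $F=\sum_\kk F_\kk a_\kk$ with $F_\kk\in R$. We call $F$ \emph{unipotent} if $F_\emptyset=1$. Limits, holomorphy and growth conditions are always meant coefficientwise. Define derivations by
\[
\partial a_1=0,\qquad\partial a_{k+1}=-ka_k,\qquad\nabla=\frac d{dz}-\partial .
\]

For $\hbar\in R$ put
\[
e_1^\hbar(z)=\frac{\hbar}{e^{\hbar z}-1},\qquad e^\hbar_{k+1}=-\frac1k\frac{d}{dz}e^\hbar_k,\qquad A^\hbar(z)=1+\sum_{k\ge1}e_k^\hbar(z)\,a_k .
\]
Then $e_k^\hbar\in z^{-k}+R[[z]]$, $e_k^0=z^{-k}$ and $\nabla A^\hbar=0$. Since $e^\hbar_2=(e^\hbar_1)^2+\hbar e^\hbar_1$, the $R$-span $\cP^\hbar$ of the $e^\hbar_k$ equals $e_1^\hbar R[e_1^\hbar]$. Thus it is closed under products, and
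\begin{equation}\label{eq:split}
R((z))=\cP^\hbar\oplus R[[z]].
\end{equation}
With $w=e^{\hbar z}$, a second basis of $\cP^\hbar$ is
\[
f_k^\hbar=\frac{\hbar^kw^{k-1}}{(1-w)^k}=(-1)^ke_1^\hbar\,(e_1^\hbar+\hbar)^{k-1}\qquad(k\ge1).
\]
The change of basis is triangular and homogeneous over $\Q[\hbar]$, and it preserves the span of the elements with $k\ge2$. We extend $\langle F\mid e^\hbar_{k_1},\dots,e^\hbar_{k_r}\rangle=F_\kk$ multilinearly to arguments in $\cP^\hbar$.

Finally, set
\[
\nu_\hbar=-\hbar^{-1}\log(1-\hbar a_1)=a_1+\tfrac12\hbar a_1^2+\cdots .
\]
For $\hbar\in\C^\times$, the space $\cP^\hbar$ consists of the rational functions of $w$ that vanish at $\infty$ and have no pole other than $1$. The series $A^\hbar$ takes the value $1$ at $w=\infty$ and the value $1-\hbar a_1=e^{-\hbar\nu_\hbar}$ at $w=0$.

\subsection{Gauge transformations}\label{sec:arrows}

In this subsection we introduce the groupoid in which we shall work. We begin with a formal Birkhoff factorization.

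\begin{lemma}\label{lem:birkhoff}
Let $\hbar,\hbar'\in R$, and let $G\in\cW_{R[[z]]}$ be unipotent. There are a unique unipotent $\tG\in\cW_{R[[z]]}$ and a unique continuous automorphism $\theta$ of the $R$-algebra $\cW_R$ such that
\begin{equation}\label{eq:arrow}
G\,A^\hbar=\theta(A^{\hbar'})\,\tG .
\end{equation}
The series $\theta(a_k)-a_k$ involves only words of weight greater than $k$.
\end{lemma}

\begin{proof}
We solve $GA^\hbar=B\tG$ with $B$ unipotent and $B_\kk\in\cP^{\hbar'}$ for $\kk\ne\emptyset$. The coefficient of $a_\kk$ expresses $B_\kk+\tG_\kk$ by $G$ and by coefficients of smaller depth. So $B_\kk$ and $\tG_\kk$ are determined by \eqref{eq:split}. We find $B_{(k)}=e_k^{\hbar'}$, and by induction $B_\kk$ has a pole of order less than $\wt(\kk)$ in depth at least two. Let $\theta(a_k)$ be the coefficient of $e_k^{\hbar'}$ in $B$.
\end{proof}

We call $g=(G,\tG,\theta)$ an \emph{arrow} $\hbar\to\hbar'$. Arrows form a groupoid, in which the composite of $g$ and $g'\colon\hbar'\to\hbar''$ is
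\[
g'g=\big(\theta(G')G,\ \theta(\tG')\tG,\ \theta\theta'\big).
\]
An arrow acts on $F\in\cW_R$ in two ways:
\[
g^*F=\theta(F)\,G(0),\qquad g^\sharp F=\tG(0)^{-1}\theta(F)\,G(0).
\]
We have $(g'g)^*=g^*g'^*$ and $(g'g)^\sharp=g^\sharp g'^\sharp$. We write
\[
P(g)=g^\sharp1=\tG(0)^{-1}G(0).
\]

The coefficient of $z^ja_\kk$ in $G$ is a coordinate of weight $\wt(\kk)+j$ on the space of arrows. We give $\hbar$ and $\hbar'$ weight one. All the operations above are then given by homogeneous polynomials over $\Q$. Multiplying each coordinate of weight $k$ by $\lambda^k$ yields an arrow $\lambda\cdot g\colon\lambda\hbar\to\lambda\hbar'$, and this scaling respects composition. In particular the arrows $0\to0$ form a graded prounipotent group $M$.

\begin{definition}
An arrow $g\colon\hbar\to\hbar'$ is \emph{special} if
\[
G_{(1)}(0)=0,\qquad\theta(\nu_{\hbar'})=\nu_\hbar,\qquad\nabla G=c\,\nu_\hbar G
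\]
for a scalar $c=c(g)$.
\end{definition}

The coefficient of $a_1$ shows that $c(g)$ is a linear function of weight two of the coordinates. So being special is a closed condition. If $c(g)=0$, then $G=e^{z\partial}G(0)$.

\begin{lemma}\label{lem:special}
Special arrows form a subgroupoid on which $c$ is additive. They satisfy $\nabla\tG=c\,\nu_\hbar\tG$.
\end{lemma}

\begin{proof}
Let $g$ be special, and put $B=\theta(A^{\hbar'})$ and $\nu=\nu_\hbar$. Applying $\nabla$ to \eqref{eq:arrow} gives
\[
B^{-1}(c\nu B-\nabla B)=(\nabla\tG)\tG^{-1}.
\]
The left-hand side minus $c\nu$ has coefficients in $\cP^{\hbar'}$, while the right-hand side has no pole. So both sides equal $c\nu$. Hence $\nabla B=c[\nu,B]$, which means that $(\theta\partial-\partial\theta)F=c[\nu,\theta F]$ for all $F$. For any $G'$ it follows that
\[
\nabla\big(\theta(G')G\big)=\theta(\nabla G')G+c\,\nu\,\theta(G')G .
\]
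Therefore $g'g$ is special if and only if $g'$ is, and then $c(g'g)=c(g')+c(g)$.
\end{proof}

\subsection{The generating series and its symmetrization}

In this subsection we define $Z_\cS(\kk;\hbar')$. Let $\hbar,\omega\in\C^\times$ be such that $q=e^{\hbar\omega}$ satisfies $|q|<1$, and put
\[
\Gamma_{\hbar,\omega}(z)=\lim_{N\to\infty}e^{N\hbar\nu_\hbar}A^\hbar(z+N\omega)\cdots A^\hbar(z+2\omega)A^\hbar(z+\omega).
\]
This is the product of the factors $e^{m\hbar\nu_\hbar}A^\hbar(z+m\omega)e^{-(m-1)\hbar\nu_\hbar}$, which tend to $1$ exponentially fast. So $\Gamma_{\hbar,\omega}$ is a meromorphic function of $w\in\C$, equal to $1$ at $w=0$, and
\begin{equation}\label{eq:Gamma}
\Gamma_{\hbar,\omega}(z-\omega)=e^{\hbar\nu_\hbar}\,\Gamma_{\hbar,\omega}(z)A^\hbar(z).
\end{equation}
We set $\Phi=e^{s\nu_\hbar}\Gamma_{\hbar,\omega}(0)$, where $s$ is chosen so that $\Phi_{(1)}=0$.

\begin{lemma}\label{lem:Phi}
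As a function of $\hbar$ and $q$, each $\Phi_\kk$ is an element of weight $\wt(\kk)$ of $\cQ$. The $\Phi_\kk$ with admissible $\kk$ span $\cQ$ over $\Q[\hbar]$. At $q=0$ we have $\Phi=1$.
\end{lemma}

\begin{proof}
For admissible $\kk$ we have $\langle\Phi\mid f^\hbar_{k_1},\dots,f^\hbar_{k_r}\rangle=\hbar^{\wt(\kk)}\zeta_q(\kk)$. This settles the admissible indices.

Consider the series $F$ for which $\langle F\mid\cdot\,\rangle$ is a character of the stuffle algebra of words in $\cP^\hbar$. They are the group-like elements of a complete Hopf algebra, so they are closed under products, complex powers and limits. They include all values of $A^\hbar$, and hence $\Phi$. Let $\mathbf l$ be admissible. The stuffle product writes $0=\Phi_{(1)}\Phi_{(\{1\}^j,\mathbf l)}$ as $(j+1)\Phi_{(\{1\}^{j+1},\mathbf l)}$ plus a homogeneous $\Q[\hbar]$-linear combination of coefficients with at most $j$ leading ones. Induction on $j$ proves the first claim. The last claim is clear from the product.
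\end{proof}

For $k\ge2$ we have $\Phi_{(k)}=\frac{(-\hbar)^k}{(k-1)!}\sum_{m,n>0}n^{k-1}q^{mn}$. This shows that $\E_2,\E_4,\E_6\in\cQ$.

\begin{definition}\label{def:sym}
Over $R=\cQ[\hbar']$, let $g\colon\hbar\to\hbar'$ be the arrow with $G=e^{z\partial}\Phi$, and put $\Pi=P(g)$. We define
\[
Z_\cS(\kk;\hbar')=\langle\Pi\mid f^\hbar_{k_1},\dots,f^\hbar_{k_r}\rangle,\qquad Z_\cS(\kk)=Z_\cS(\kk;0).
\]
\end{definition}

\begin{example}
In depth one we have $\Pi_{(k)}=(e_k^{\hbar'}-e_k^\hbar)(0)$. Thus
\[
Z_\cS(1;\hbar')=\frac{\hbar'-\hbar}2,\qquad Z_\cS(2;\hbar')=\frac{\hbar^2-\hbar'^2}{12},
\]
in agreement with the values of $z_n(1;\zeta_n)$ and $z_n(2;\zeta_n)$ in \cite{BTT}. For $\hbar'=0$, one more step of the recursion gives $\Pi_{(2,1)}=3\Phi_{(3)}+\hbar^3/24$, and $Z_\cS(2,1)$ is the negative of this.
\end{example}

\section{A difference equation with two periods}\label{sec:diff}

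\subsection{Construction of the solution}

In this subsection we attach a special arrow to each pair of periods. Let $\re\omega_1,\re\omega_2>0$, and put
\[
\hbar_j=\frac{2\pi i}{\omega_j},\qquad c=\frac{2\pi i}{\omega_1\omega_2},\qquad A=A^{\hbar_1},\qquad\nu=\nu_{\hbar_1}.
\]
The words \emph{upward} and \emph{downward} refer to $\im z\to+\infty$ and $\im z\to-\infty$ in closed vertical strips. Both $e^{\hbar_1z}$ and $e^{\hbar_2z}$ tend to $0$ upward and to $\infty$ downward. We shall use repeatedly that an $\omega_2$-periodic holomorphic function of polynomial growth, on a vertical strip of width greater than $\re\omega_2$, is constant.

\begin{proposition}\label{prop:S}
There is a unique unipotent series $S(z)$ with the following properties.
\begin{enumerate}[i)]
\item It is holomorphic for $-\re\omega_2<\re z<\re\omega_1$, and of polynomial growth on closed substrips.
\item $S(z-\omega_2)=S(z)A(z)$.
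\item For some $s\in\C$, the series $S(z)e^{-cz\nu}-e^{s\nu}$ decays exponentially upward.
\item $S_{(1)}(0)=0$.
\end{enumerate}
It is holomorphic in $(z,\omega_1,\omega_2)$ and has a limit downward. For $(\omega_1,\omega_2)=(x,1)$, its Taylor coefficients at $z=0$ grow at most polynomially as $x\to\infty$ with $|\arg x|\le\pi/4$.
\end{proposition}

\begin{proof}
For two solutions, $S_1S_2^{-1}$ is $\omega_2$-periodic and hence constant. By iii) it has the form $e^{s\nu}$, and iv) gives $s=0$.

For the existence, write $S=Te^{cz\nu}$. Then ii) becomes $T(z-\omega_2)=T(z)C(z)$, where
\[
C(z)=e^{cz\nu}A(z)e^{\hbar_1\nu}e^{-cz\nu}.
\]
On $0<\re z<\re\omega_1$, the series $C-1$ is holomorphic, has polynomial growth and decays exponentially upward. We construct $T_\kk$ by induction on the depth. The equation reads $T_\kk(z-\omega_2)-T_\kk(z)=h(z)$, where $h=(T(C-1))_\kk$ is already known and has the same three properties. Put
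\begin{equation}\label{eq:integral}
T_\kk(z)=\frac1{\omega_2}\int_{b-i\infty}^{b+i\infty}\frac{h(y)\,dy}{1-e^{\hbar_2(y-z)}}\qquad\big(0<b<\re\omega_1,\quad b-\re\omega_2<\re z<b\big).
\end{equation}
The kernel is bounded, and it decays exponentially as $\im(y-z)\to-\infty$. So the integral converges and is independent of $b$. It satisfies i) and decays exponentially upward. The residue at $y=z$ gives the difference equation. The estimates are locally uniform in $\omega_1,\omega_2$, which gives the holomorphy. Finally we multiply $S$ from the left by a suitable $e^{s\nu}$ to obtain iv).

The function $(S(A-1))_\kk$ decays exponentially downward. The mirror image of \eqref{eq:integral} therefore gives a solution of the difference equation for $S_\kk$ that tends to $0$ downward. It differs from $S_\kk$ by a constant, so $S$ has a limit downward.

Now let $(\omega_1,\omega_2)=(x,1)$ with $|x|\ge4$ and $|\arg x|\le\pi/4$. On each closed substrip of $0<\re y<2$ we have, for $\kk\neq\emptyset$ and some $N$,
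\[
C_\kk(y)=O\big((1+|y|)^N\min(1,e^{-\im y/|x|})\big)
\]
uniformly in $x$. By \eqref{eq:integral} and induction, $T_\kk(z)$ is bounded by a polynomial in $|x|$ and $|z|$ on closed substrips of $-1<\re z<2$. Cauchy's estimate gives the last claim.
\end{proof}

By ii), $S$ extends meromorphically to $\C$, and its upward and downward behaviour is the same in every vertical strip.

\begin{proposition}\label{prop:psi}
The arrow $\psi(\omega_1,\omega_2)\colon\hbar_1\to\hbar_2$ with $G=S$ is special, and $c(\psi)=c$. It satisfies
\[
\tG(z)=S(z+\omega_1-\omega_2),\qquad\theta(A^{\hbar_2})(z)=S(z)S(z+\omega_1)^{-1}.
\]
\end{proposition}

\begin{proof}
Put $B(z)=S(z)S(z+\omega_1)^{-1}$. Since $A$ is $\omega_1$-periodic, $B$ is $\omega_2$-periodic and
\[
B(z)=S(z)A(z)S(z+\omega_1-\omega_2)^{-1}.
\]
The first expression is holomorphic for $-\re\omega_2<\re z<0$. The second has no pole on $\re z=0$ other than $0$. Moreover $B$ tends to $1$ downward and to $e^{-c\omega_1\nu}=e^{-\hbar_2\nu}$ upward. Hence $B-1$ has coefficients in $\cP^{\hbar_2}$, and the uniqueness in Lemma \ref{lem:birkhoff} gives the two formulas. The upward limit shows that $\theta(\nu_{\hbar_2})=\nu$.

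Since $\nabla A=0$, the series $(\nabla S)S^{-1}$ is $\omega_2$-periodic and hence constant. Its upward limit is $c\nu$.
\end{proof}

By uniqueness,
\begin{equation}\label{eq:hom}
\psi(\omega_1/\lambda,\omega_2/\lambda)=\lambda\cdot\psi(\omega_1,\omega_2)
\end{equation}
for $\lambda>0$. Hence a coordinate of weight $k$ of $\psi$ is $\omega_2^{-k}$ times a holomorphic function of $\omega_1/\omega_2$ on the cut plane $\C'=\C\setminus\R_{\le0}$. In this way we extend $\psi$ to all pairs with $\omega_1/\omega_2\in\C'$. Then \eqref{eq:hom} holds for all $\lambda\in\C^\times$.

\subsection{Connection with $q$-series and with roots of unity}

In this subsection we prove three identities for $\psi$. For $\im(\omega_2/\omega_1)>0$, let $\Phi(\omega_1,\omega_2)$ be the value of $\Phi$ at $\hbar=\hbar_1$ and $q=e^{2\pi i\omega_2/\omega_1}$. We use the same notation for elements of $\cQ$.

\begin{theorem}\label{thm:psi}
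\begin{enumerate}[i)]
\item $\psi(\omega_1,\omega_2)=\psi(\omega_1+\omega_2,\omega_2)\,\psi(\omega_1,\omega_1+\omega_2)$.
\item $\Phi(\omega_1,\omega_2)=\psi(\omega_1,\omega_2)^*\,\Phi(\omega_2,-\omega_1)$ if $\im(\omega_2/\omega_1)>0$.
\item $P(\psi(n,1))=A(n-1)\cdots A(2)A(1)$ for every integer $n\ge1$, where $A=A^{2\pi i/n}$.
\end{enumerate}
\end{theorem}

\begin{proof}
By homogeneity we may assume that $\re\omega_1,\re\omega_2>0$.

i) Let $S_1$ and $\theta_1$ belong to $(\omega_1,\omega_1+\omega_2)$, and put $B_1=\theta_1(A^{2\pi i/(\omega_1+\omega_2)})$. Let $S_2$ be the image under $\theta_1$ of the solution for $(\omega_1+\omega_2,\omega_2)$. Then
\[
S_2(z-\omega_2)=S_2(z)B_1(z),\qquad B_1(z)S_1(z-\omega_2)=S_1(z)A(z).
\]
So $S_2S_1$ has property ii) of Proposition \ref{prop:S}. It has the other three properties as well, because the constants $c$ of the two pairs add up to $2\pi i/\omega_1\omega_2$. Hence $S_2S_1=S$.

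ii) Let $S$, $s$ and $\theta$ belong to $(\omega_1,\omega_2)$, and put
\[
S'=\theta(\Gamma_{\hbar_2,-\omega_1})\,S,\qquad S''=e^{(s+cz)\nu}\,\Gamma_{\hbar_1,\omega_2}.
\]
By \eqref{eq:Gamma} and Proposition \ref{prop:psi}, both satisfy
\[
F(z-\omega_2)=F(z)A(z),\qquad F(z+\omega_1)=e^{\hbar_2\nu}F(z).
\]
Thus $H=S'S''^{-1}$ is $\omega_2$-periodic, satisfies $H(z+\omega_1)=e^{\hbar_2\nu}H(z)e^{-\hbar_2\nu}$, and tends to $1$ upward. A non-zero coefficient of $H-1$ of least weight would be an elliptic function tending to $0$ upward. So $H=1$. Setting $z=0$ gives ii) up to a left factor $e^{s'\nu}$, and the coefficient of $a_1$ shows that $s'=0$.

iii) We have $\tG(0)=S(n-1)$ and $S(0)=S(n-1)A(n-1)\cdots A(1)$.
\end{proof}

\section{Algebraic structure}\label{sec:alg}

\subsection{The group generated by the solutions}

In this subsection we work over $\C$ and define the group of Theorem \ref{main3}.

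Let $\kappa_\hbar\colon0\to\hbar$ be the arrow with $G=1$. Form $M\rtimes\C^\times$, where $\lambda m\lambda^{-1}=\lambda\cdot m$. To an arrow $g\colon\hbar\to\hbar'$ with $\hbar\hbar'\ne0$ we attach the class
\[
[g]=\hbar'^{-1}\,\big(\kappa_{\hbar'}^{-1}g\,\kappa_\hbar\big)\,\hbar\ \in M\rtimes\C^\times .
\]
This respects composition and identifies $M\rtimes\C^\times$ with the set of such arrows up to scaling. Let $\mathcal G$ be the smallest Zariski closed subgroup containing all $[\psi(\omega_1,\omega_2)]$. By Lemma \ref{lem:special} it consists of classes of special arrows.

The class of $\psi(1,1)$ is unipotent, so its complex powers lie in $\mathcal G$. Since $c(\psi(1,1))\neq0$, some arrow $g_0=\psi(1,1)^s\psi(2,1)$ has $c(g_0)=0$. Its class lies over $\frac12\in\C^\times$. Because $2^{-k}\neq1$ for $k\ge1$, we can solve $[g_0]=m_0\frac12m_0^{-1}$ for $m_0\in M$, one weight at a time. The powers of $[g_0]$ are dense in $m_0\C^\times m_0^{-1}$. So this torus lies in $\mathcal G$, and $c$ vanishes on it. Consequently
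\[
\mathcal G=m_0\,(\tU\rtimes\C^\times)\,m_0^{-1}
\]
for a graded closed subgroup $\tU\subset M$.

Put $K_\hbar=\kappa_\hbar(\hbar\cdot m_0)\colon0\to\hbar$. It is polynomial in $\hbar$, and $K_0$ is the identity. The arrows whose class lies in $\mathcal G$ are exactly
\begin{equation}\label{eq:KuK}
K_{\hbar'}\,u\,K_\hbar^{-1}\qquad(u\in\tU).
\end{equation}
By continuity these arrows are special also when $\hbar\hbar'=0$, and $c(K_\hbar)=0$. In particular $\tU$ has no component of weight one. We define
\[
U=\{u\in\tU\mid c(u)=0\}.
\]

\begin{lemma}\label{lem:d}
There is a one-parameter subgroup $(d^s)_{s\in\C}$ of $\tU$ with $c(d^s)=s$ and $\lambda\cdot d^s=d^{\lambda^2s}$, which satisfies $P(d^s)=1$. Every arrow $g$ of the form \eqref{eq:KuK} satisfies $P(g)=P(K_{\hbar'}vK_\hbar^{-1})$ for some $v\in U$.
\end{lemma}

\begin{proof}
For $\hbar=2\pi i/\omega$ write
\[
K_\hbar^{-1}\psi(\omega,\omega)K_\hbar=\exp\sum_{k\ge2}\hbar^k\delta_k,
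\]
where $\delta_k$ has weight $k$ in the Lie algebra of $\tU$. The value of $c$ on this element is $\hbar^2/2\pi i$. Hence the arrow
\[
d_\hbar^s=K_\hbar\exp\Big(2\pi is\sum_{k\ge2}\hbar^{k-2}\delta_k\Big)K_\hbar^{-1}
\]
has $c(d_\hbar^s)=s$. By Theorem \ref{thm:psi} iii) with $n=1$, the operator $\psi(\omega,\omega)^\sharp$ fixes $1$, and so do its complex powers. Thus $P(d_\hbar^s)=1$ for $\hbar\neq0$, and then also for $\hbar=0$. We take $d^s=d_0^s$. The last claim follows from $P(d_{\hbar'}^{-c(g)}g)=P(g)$.
\end{proof}

We now rewrite the three-term relation. Set
\[
Q(\omega_1,\omega_2)=K_{\hbar_2}^{-1}\psi(\omega_1,\omega_2)K_{\hbar_1}\in\tU,\qquad Y(x)=Q(x,1)\,d^{-2\pi i/x}\in U .
\]
Let $\tau_\lambda$ be the endomorphism $u\mapsto d^{2\pi i\lambda}(\lambda\cdot u)d^{-2\pi i\lambda}$ of $U$. By \eqref{eq:hom}, Theorem \ref{thm:psi} i) becomes
\begin{equation}\label{eq:three}
Y(x)=Y(x+1)\,V(x),\qquad V(x)=\tau_{1-y}\big(Y(y)\big),\qquad y=\frac x{x+1}.
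\end{equation}
Here $Y$ is holomorphic on $\C'$. The function $V$ is holomorphic outside $[-1,0]$, including at infinity, and $V=1+O(x^{-2})$.

\subsection{Algebraic independence}

In this subsection we show that every solution of \eqref{eq:three} is a generic point of $U$. By a \emph{character} we mean an algebraic homomorphism to the additive group. For a character $\chi$ of $U$ we put $\phi_\chi(x)=\chi(Y(x))$.

\begin{lemma}\label{lem:key}
If $\phi_\chi$ extends holomorphically to $\C^\times$, then $\chi=0$.
\end{lemma}

\begin{proof}
Let $N$ be the space of all such characters. We first show that $N$ is graded and stable under conjugation by $d^s$.

Let $\chi\in N$, and write $\chi\circ\tau_\lambda=\sum_{m=0}^L\lambda^m\chi_m$ with characters $\chi_m$. The half-line $y<0$ corresponds to $-1<x<0$. So by \eqref{eq:three} the function
\[
\sum_m(1-y)^m\phi_{\chi_m}(y)=\phi_\chi(x)-\phi_\chi(x+1)
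\]
extends across $y<0$. For every character $\chi'$, the difference $\phi_{\chi'}(y-1)-\phi_{\chi'}(y)=\chi'(V(y-1))$ also extends across $y<0$. Replacing $y$ by $y-n$, we see that the same is true of
\[
\sum_m(1-y+n)^m\phi_{\chi_m}(y)\qquad(n=0,\dots,L).
\]
The Vandermonde determinant of this system is a non-zero constant, so all $\chi_m$ lie in $N$. Thus $N$ is stable under every $\tau_\lambda$. The powers of $\tau_1$ show that it is stable under conjugation by $d^s$ for $s\in2\pi i\Z_{\ge0}$, and hence for all $s$. It is then stable under scaling too.

Suppose that $N\ne0$, and take a non-zero homogeneous $\chi\in N$ of least weight $k\ge2$. It is invariant under conjugation by $d^s$. So $\phi=\phi_\chi$ satisfies
\begin{equation}\label{eq:LZ}
\phi(x)-\phi(x+1)=(x+1)^{-k}\phi\Big(\frac x{x+1}\Big).
\end{equation}
Let $\phi_+$ be the entire part of the Laurent series of $\phi$. By \eqref{eq:LZ}, the difference $\phi_+(x)-\phi_+(x+1)$ tends to $0$ at infinity, so $\phi_+$ is periodic. By Proposition \ref{prop:S} it has polynomial growth for $|\arg x|\le\pi/4$. Hence it is a constant $\alpha$.

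The function $\phi_0=\phi-\alpha(1-x^{-k})$ also solves \eqref{eq:LZ}, and it vanishes at infinity. Suppose that it is non-zero, and let $j\ge1$ be its order there. The left-hand side of \eqref{eq:LZ} then has order exactly $j+1$ at infinity, so $j\ge k-1$. Near $x=-1$, the same equation shows that $\phi_0$ has at most a pole of order $k-j\le1$ at $0$. So $\phi_0$ is a multiple of $1/x$, and $k=2$. In all cases
\[
\phi(x)=\alpha(1-x^{-k})+\beta\,\frac{2\pi i}x,\qquad\text{with }\beta=0\text{ unless }k=2.
\]

Extend $\chi$ to a character $\tilde\chi$ of weight $k$ of $\tU$ by $\tilde\chi(d^s)=-\beta s$. Then
\[
\tilde\chi\big(Q(\omega_1,\omega_2)\big)=\alpha'(\hbar_2^k-\hbar_1^k),\qquad\alpha'=(2\pi i)^{-k}\alpha .
\]
The arrows \eqref{eq:KuK} with $\tilde\chi(u)=\alpha'(\hbar'^k-\hbar^k)$ define a closed subgroup of $\mathcal G$. It contains all $[\psi(\omega_1,\omega_2)]$, so it equals $\mathcal G$. Taking $\hbar=\hbar'$ gives $\tilde\chi=0$, a contradiction.
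\end{proof}

Let $\cK$ be the field of germs of meromorphic functions at $x=\infty$, with the automorphism $\sigma f(x)=f(x+1)$. Its fixed field is $\C$.

\begin{proposition}\label{prop:generic}
Let $R\ne0$ be a commutative $\cK$-algebra with an automorphism extending $\sigma$. If $\eta\in U(R)$ satisfies $\eta=\sigma(\eta)V$, then evaluation at $\eta$ is an injective map $\cK\otimes\cO(U)\to R$.
\end{proposition}

\begin{proof}
Extend $\sigma$ to $\cK\otimes\cO(U)$ by $(\sigma f)(u)=f(uV^{-1})$ for $f\in\cO(U)$. The kernel $I$ of the evaluation is then stable under $\sigma$.

We claim that the fixed elements of $\sigma$ are the constants. They form a complex vector space stable under left translation by $U(\C)$, and this action is locally unipotent. If the space is larger than $\C$, it therefore contains some $f\notin\C$ with $f(vu)-f(u)\in\C$ for all $v\in U(\C)$. Then $f=\chi+f_0$, where $\chi$ is a non-zero character and $f_0\in\cK$. The equation $\sigma f=f$ reads $\chi(V)=\sigma f_0-f_0$. By \eqref{eq:three}, the function $\phi_\chi+f_0$ is periodic on a right half-plane, so it is the restriction of an entire function. By the identity theorem, $\phi_\chi$ extends across a half-line $x<-x_1$. By \eqref{eq:three} again, it extends across $x<0$. This contradicts Lemma \ref{lem:key} and proves the claim.

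Order a homogeneous basis of $\cO(U)$ by weight. The action of $\sigma$ is unitriangular in this basis. If $I\ne0$, take $f\in I$ with leading coefficient $1$ and with the least possible leading basis element. Then $\sigma f-f\in I$ must vanish. So $f=1$, which is absurd.
\end{proof}

\subsection{The algebra of $q$-multiple zeta values}

In this subsection we describe $\cQ$ and $\cN$ in terms of $U$.

\begin{theorem}\label{thm:structure}
There is an isomorphism of graded algebras
\[
\cQ\otimes\C\simeq\C[\hbar,\E_2,\E_4,\E_6]\otimes\cO(U).
\]
Moreover, the formula $\Phi=(K_{\hbar'}uK_\hbar^{-1})^*1$ with $u\in U$ defines an isomorphism
\begin{equation}\label{eq:N}
\cN\otimes\C\simeq\C[\hbar,\hbar']\otimes\cO(U).
\end{equation}
\end{theorem}

\begin{proof}
Let $W$ be the affine space of unipotent series, and put $\Psi=K_\hbar^*\Phi$. By Lemma \ref{lem:Phi}, the pair $(\hbar,\Psi)$ embeds $\mathcal X=\Spec(\cQ\otimes\C)$ in $\mathbb A^1\times W$. The points $(\hbar_1,\Psi(\omega_1,\omega_2))$ are dense in $\mathcal X$. Theorem \ref{thm:psi} ii) reads
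\begin{equation}\label{eq:Psi}
\Psi(\omega_1,\omega_2)=Q(\omega_1,\omega_2)^*\,\Psi(\omega_2,-\omega_1).
\end{equation}
The functions $\E_4$ and $\E_6$ are invariant under this change of basis, while
\begin{equation}\label{eq:E2}
\E_2(\omega_1,\omega_2)=\E_2(\omega_2,-\omega_1)-12\,\frac{2\pi i}{\omega_1\omega_2}.
\end{equation}

\emph{The group $U$ preserves $\mathcal X$ and fixes the $\E_j$.}
Let $\im x_0<0$ and $\Psi_0=\Psi(1,-x_0)$. For $x\in x_0+\Z$ we have $\Psi(1,-x)=\Psi_0$. So \eqref{eq:Psi} gives
\[
\mathbf p_x:=\Big(\frac{2\pi i}x,\ \Psi(x,1)\Big)=\Big(\frac{2\pi i}x,\ \big(Y(x)d^{2\pi i/x}\big)^*\Psi_0\Big).
\]
Apply Proposition \ref{prop:generic} to $\eta=Y$, with $R$ the ring of germs of sequences indexed by $x\in x_0+\Z_{\ge0}$. It shows that a polynomial vanishing at all these $\mathbf p_x$ vanishes at $(s,(ud^s)^*\Psi_0)$ for all $s\in\C$ and $u\in U$. As $U$ is normal in $\tU$, the polynomial vanishes on the $U$-orbit of $\mathbf p_{x_0}$. Hence this orbit lies in $\mathcal X$. The functions $\E_2+12\hbar$, $\E_4$ and $\E_6$ are constant on the $\mathbf p_x$, and hence on the orbit. The assertion follows by scaling and density.

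\emph{The invariants.}
Let $f\in\cO(W)$ be $U$-invariant and of weight $k$, and put $\Psi^\circ=(d^{\E_2/12})^*\Psi$. By \eqref{eq:Psi} and \eqref{eq:E2}, the series $\Psi^\circ(\omega_1,\omega_2)$ and $\Psi^\circ(\omega_2,-\omega_1)$ lie in the same $U$-orbit. So $\hbar^{-k}f(\Psi^\circ)$, which is holomorphic for $|q|<1$, is a modular form of weight $k$. Thus $f(\Psi^\circ)\in\C[\E_4,\E_6]$. Since $d^s$ normalizes $U$, the function $f\circ(d^{-s})^*$ is a polynomial in $s$ with $U$-invariant coefficients. It follows that $f(\Psi)\in\C[\E_2,\E_4,\E_6]$.

\emph{The decomposition.}
An element of $U$ satisfies $G=e^{z\partial}G(0)$. So the map $u\mapsto u^*1$ is injective on the tangent space at the identity. Choose a graded linear subspace $W'\subset W$ through $1$ that is complementary to the image. The action map $U\times W'\to W$ respects the positive gradings and is bijective on tangent spaces. Hence it is an isomorphism.

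By the second step, the $W'$-component of $\Psi$ is a polynomial $\Psi'(\E_2,\E_4,\E_6)$. The elements $\hbar,\E_2,\E_4,\E_6$ are algebraically independent. Together with the first step, this shows that $\Psi=u^*\Psi'(\E_2,\E_4,\E_6)$ defines an isomorphism $\mathbb A^4\times U\simeq\mathcal X$.

Finally, at $q=0$ and $\hbar=\hbar'$ we have $\Psi=K_{\hbar'}^*1$ and $\E_j=\hbar'^j$. Hence $K_{\hbar'}^*1=v^*\Psi'(\hbar'^2,\hbar'^4,\hbar'^6)$ for some $v\in U(\C[\hbar'])$. Replacing $u$ by $vu$ gives \eqref{eq:N}.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

Under \eqref{eq:N}, the arrow of Definition \ref{def:sym} becomes $K_{\hbar'}uK_\hbar^{-1}$, because the latter is special with $c=0$. Thus
\begin{equation}\label{eq:Pi}
\Pi=P\big(K_{\hbar'}uK_\hbar^{-1}\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main2}]
We first show that $\hbar$, $\hbar'$ and the $\Pi_\kk$ generate $\cN$. By the graded Nakayama lemma and \eqref{eq:Pi}, it suffices to prove that $u\mapsto P(u)$ is injective on the Lie algebra of $U$.

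Take a homogeneous element of weight $k$ in the kernel. Write it as $G=1+\varepsilon\gamma$, $\tG=1+\varepsilon\tilde\gamma$, where $\varepsilon^2=0$. Then $\gamma(0)=\tilde\gamma(0)$, and $\nabla\gamma=\nabla\tilde\gamma=0$ by Lemma \ref{lem:special}. So $\gamma=\tilde\gamma$. By \eqref{eq:arrow} and $\theta(a_1)=a_1$, the commutator $[\gamma,A^0]$ contains only powers $z^j$ with $j\le-2$.

Suppose that $\gamma=\sum_{j=0}^l\gamma_jz^j$ with $\gamma_l\neq0$. The coefficient of $z^{l-1}$ gives $[\gamma_l,a_1]=0$. So $\gamma_l=\lambda a_1^r$ with $\lambda\neq0$ and $r=k-l$. If $l\ge1$, the coefficient of $z^{l-2}$ gives $[\gamma_{l-1},a_1]+[\gamma_l,a_2]=0$, whence
\[
\gamma_{l-1}\in\lambda\sum_{i=0}^{r-1}a_1^ia_2a_1^{r-1-i}+\C a_1^{r+1}.
\]
Then $\partial\gamma_{l-1}=-r\gamma_l$. On the other hand $\nabla\gamma=0$ gives $\partial\gamma_{l-1}=l\gamma_l$, which is a contradiction. So $\gamma=\lambda a_1^k$. By \eqref{eq:N}, this is a non-zero tangent vector of $\Spec(\cQ\otimes\C)$ at $(\hbar,\Phi)=(0,1)$ which kills $\hbar$ and all admissible coefficients. That contradicts Lemma \ref{lem:Phi}, and the first assertion is proved.

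By Lemma \ref{lem:d} and \eqref{eq:Pi}, there is a complex point of $\Spec\cN$ with
\[
\hbar=\frac{2\pi i}n,\qquad\hbar'=2\pi i,\qquad\Pi=P(\psi(n,1)).
\]
Let $\zeta_n=e^{2\pi i/n}$. By Theorem \ref{thm:psi} iii), the value of $Z_\cS(\kk;\hbar')$ at this point is
\[
\Big(\frac{\hbar}{1-\zeta_n}\Big)^{\wt(\kk)}z_n(\kk;\zeta_n).
\]
Scaling by $(1-\zeta_n)/\hbar$ gives the required homomorphism. Its image lies in $\Q(\zeta_n)$ by the first assertion. The other primitive roots are obtained by Galois conjugation.
\end{proof}

\section{Reduction modulo $p$}

\subsection{A formal gauge transformation}

In this subsection we construct the formal series which converts finite multiple zeta values into their cyclotomic analogues. Put $t=2\pi i/x$.

Since $V=1+O(t^2)$, there is a unique $\widehat Y\in U(\C[[t]])$ with
\[
\widehat Y=\sigma(\widehat Y)V,\qquad\widehat Y\equiv1\bmod t.
\]
Indeed, $1-\sigma$ maps $t\,\C[[t]]$ bijectively onto $t^2\C[[t]]$, so we can solve the equation one weight at a time. Consider the arrow
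\[
\mathcal F=(G,\tG,\theta)=\widehat Y\,d^{\,t}K_t^{-1}\colon\ t\longrightarrow0
\]
over $\C[[t]]$. It is the identity modulo $t$.

\begin{lemma}\label{lem:formal}
The coefficients of $G$ lie in $\C[z][[t]]$, and $\tG(z)=G(z-1)$. Moreover, $H=G(0)^{-1}G$ has coefficients in $\Q[z][[t]]$, and the automorphism $\rho(F)=G(0)^{-1}\theta(F)G(0)$ is defined over $\Q[[t]]$.
\end{lemma}

\begin{proof}
The equation for $\widehat Y$ says that $\mathcal F=\sigma(\mathcal F)\,\psi(x,x+1)$. Let $S$ and $\theta_1$ belong to $\psi(x,x+1)$. By Proposition \ref{prop:psi},
\begin{equation}\label{eq:GG}
G=\theta_1(\sigma G)\,S(z),\qquad\tG=\theta_1(\sigma\tG)\,S(z-1).
\end{equation}
By homogeneity, the coefficients of $S$ are convergent power series in $zt$ and $t$. So they lie in $\C[z][[t]]$.

The first equation expresses $(1-\sigma)G_\kk$ by coefficients of lower weight. Each Taylor coefficient of $G_\kk$ in $t$ is a finite linear combination of those of $(1-\sigma)G_\kk$. So $G_\kk\in\C[z][[t]]$ by induction. The same recursion shows that the second equation has only one solution congruent to $1$ modulo $t$. Both $\tG(z)$ and $G(z-1)$ are such solutions, so they agree.

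Now \eqref{eq:arrow} becomes
\begin{equation}\label{eq:tele}
H(z)A^t(z)=\rho(A^0)(z)\,H(z-1),\qquad H(0)=1.
\end{equation}
By induction on the depth, $H_\kk(z)-H_\kk(z-1)-\rho(A^0)_\kk$ lies in $\Q[z,z^{-1}][[t]]$. Separating the negative powers of $z$ from the others proves the rationality.
\end{proof}

\subsection{Proofs of Theorems \ref{main1} and \ref{main3}}

Put $\overline\cQ=\cQ/(\E_2,\E_4,\E_6)=\cN/\hbar'\cN$. By \eqref{eq:N},
\begin{equation}\label{eq:Qbar}
\overline\cQ\otimes\C\simeq\C[\hbar]\otimes\cO(U).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main1}]
By Theorem \ref{main2}, every polynomial relation over $\Q$ among the generators $\hbar$, $\hbar'$, $Z_\cS(\kk;\hbar')$ of $\cN$ holds for $1-\zeta_p$, $p(1-\zeta_p)$, $z_p(\kk;\zeta_p)$. These numbers lie in $\Z[\zeta_p]$, so for almost all $p$ we may reduce the relation modulo $p$. We obtain a homomorphism
\[
\pi\colon\overline\cQ\longrightarrow\cZ^\cyc,\qquad\hbar\longmapsto\varpi,\quad Z_\cS(\kk)\longmapsto Z(\kk),
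\]
which maps the part of weight $k$ onto $\cZ_k^\cyc$. It remains to prove that $\pi$ is injective.

We have $\Z[\zeta_p]/(p)=\F_p[\zeta_p]/(\zeta_p-1)^{p-1}$. So for $p>N$, the substitution $\zeta_p\mapsto e^t$ defines a homomorphism to $\F_p[t]/(t^N)$. These maps combine to a homomorphism $\cA^\cyc\to\cA[[t]]$. Put $\mu=(1-e^t)/t$. Then $\pi(\hbar)$ is sent to $\mu t$, and $\pi(\Pi_\kk)$ to $\mu^{\wt(\kk)}\Xi_\kk$, where
\[
\Xi=\big(A^t(p-1)\cdots A^t(2)A^t(1)\bmod p\big)_p\in\cW_{\cA[[t]]}.
\]
Its constant term is $\Xi_0=\sum_\kk\zeta_\cA(\kk)a_\kk$.

In bounded weight and modulo $t^N$, the identity \eqref{eq:tele} involves only finitely many Laurent polynomials in $z$ over $\Q$. For large $p$ we may therefore evaluate it at $z=1,\dots,p-1$ in $\F_p$. The product telescopes, and $H(p-1)\equiv H(-1)$. Hence
\begin{equation}\label{eq:Xi}
\Xi=H(-1)^{-1}\rho(\Xi_0).
\end{equation}

Let $\iota\colon\cA\to\C$ be any ring homomorphism. Such maps exist, since each residue field of $\cA$ has characteristic zero and at most the cardinality of the continuum. Composing our maps, we obtain a homomorphism of $\C$-algebras
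\begin{equation}\label{eq:piiota}
\pi_\iota\colon\overline\cQ\otimes\C\longrightarrow\C[[t]].
\end{equation}
We shall show that it is injective.

By \eqref{eq:Qbar}, the map $\pi_\iota$ is the evaluation at a point $(\mu t,\ \mu\cdot v)$ with $v\in U(\C[[t]])$. By \eqref{eq:Pi} we have $P(vK_t^{-1})=\iota\Xi$, and by the first assertion of Theorem \ref{main2} this equation determines $v$. Let $u\in U(\C)$ be the value of $v$ at $t=0$, so that $\iota\Xi_0=P(u)$. Using \eqref{eq:Xi} and Lemmas \ref{lem:formal} and \ref{lem:d}, we find
\[
\iota\Xi=\mathcal F^\sharp P(u)=P(u\mathcal F)=P\big(d^{-t}u\widehat Yd^{\,t}K_t^{-1}\big).
\]
Therefore $v=d^{-t}\eta\,d^{\,t}$, where $\eta=u\widehat Y$.

The point $\eta$ satisfies $\eta=\sigma(\eta)V$. By Proposition \ref{prop:generic} with $R=\C((t))$, evaluation at $\eta$ is injective on $\cK\otimes\cO(U)$. The same holds for $\mu\cdot v$, which is the image of $\eta$ under an automorphism of $U$ defined over $\cK$. Finally, $\mu t=1-e^t\in\cK$ is transcendental over $\C$. So $\pi_\iota$ is injective, and hence so is $\pi$.
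\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Choose a minimal system of homogeneous generators of $\overline\cQ$. It remains minimal over $\C$, so it is algebraically independent by \eqref{eq:Qbar}. Hence $\cZ^\cyc\simeq\overline\cQ$ is a polynomial algebra.

The map $\Phi\mapsto e^{z\partial}\Phi$ embeds $\Spec(\overline\cQ/\hbar\overline\cQ)$ in $M$ over $\Q$. The image becomes $U$ over $\C$, so it is a graded subgroup.

The Hilbert series of $\cQ$ is $(1-X)^{-1}\sum o_kX^k$. By Theorem \ref{thm:structure}, passing to $\overline\cQ$ multiplies it by $(1-X^2)(1-X^4)(1-X^6)$.
\end{proof}

\subsection{Consequences for the Kaneko--Zagier conjecture}\label{sec:KZ}

In this subsection we deduce two statements that were predicted in \cite{BTT}. Let $\varphi_\cA\colon\cZ^\cyc\to\cZ_\cA$ be the reduction modulo $1-\zeta_p$. It is surjective and sends $Z(\kk)$ to $\zeta_\cA(\kk)$.

\begin{corollary}
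There is a surjective algebra homomorphism $\varphi_\cS\colon\cZ^\cyc\to\cZ/\zeta(2)\cZ$ with $\varphi_\cS(Z(\kk))=\zeta_\cS(\kk)$. Hence \eqref{eq:KZ} is equivalent to $\ker\varphi_\cA=\ker\varphi_\cS$.
\end{corollary}

\begin{proof}
By \cite[\S2.3]{BTT}, the limit $\xi(\kk)=\lim_{n\to\infty}z_n(\kk;e^{2\pi i/n})$ exists and lies in $\cZ+\pi i\cZ$, and its real part is $\zeta_\cS(\kk)$ modulo $\zeta(2)\cZ$. So the maps of Theorem \ref{main2} converge to a homomorphism $\cN\to\cZ+\pi i\cZ$ with
\[
\hbar\longmapsto0,\qquad\hbar'\longmapsto-2\pi i,\qquad Z_\cS(\kk;\hbar')\longmapsto\xi(\kk).
\]
Taking the real part modulo $\zeta(2)\cZ$ is a ring homomorphism that kills $\pi i$. The composite therefore factors through $\cN/\hbar'\cN\simeq\cZ^\cyc$. It is surjective by \cite{Y}.
\end{proof}

\begin{corollary}
Fix $k\ge0$. For all sufficiently large primes $p$, the numbers $z_p(\kk;\zeta_p)$ of weight $k$ span a $\Q$-vector space of dimension $\dim_\Q\cZ_k^\cyc$.
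\end{corollary}

\begin{proof}
These numbers lie in the image of the part of weight $k$ of $\cN/(\hbar'-p\hbar)$. By \eqref{eq:N}, this quotient has the same Hilbert series as $\overline\cQ$. This gives the upper bound.

Conversely, let $Z(\kk_1),\dots,Z(\kk_l)$ be a basis of $\cZ_k^\cyc$. Suppose that the $z_p(\kk_i;\zeta_p)$ are linearly dependent over $\Q$ for infinitely many $p$. Then their reductions modulo $p$ are linearly dependent over $\F_p$. Choose $\iota$ to factor through a non-principal ultraproduct of the fields $\F_p$ for these primes. We obtain a non-trivial $\C$-linear relation among the $\pi_\iota(Z_\cS(\kk_i))$. This contradicts the injectivity of \eqref{eq:piiota}.
\end{proof}

\end{document}
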